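\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\reg{\operatorname{reg}}
\def\Sing{\operatorname{Sing}}
\def\Supp{\operatorname{Supp}}
\def\Hom{\operatorname{Hom}}
\def\CC{{\mathbb C}} \def\PP{{\mathbb P}}
\def\mm{{\mathfrak m}} \def\qq{{\mathfrak q}}
\def\cA{{\mathcal A}} \def\cB{{\mathcal B}} \def\cC{{\mathcal C}}
\def\cD{{\mathcal D}} \def\cF{{\mathcal F}} \def\cG{{\mathcal G}}
\def\cH{{\mathcal H}} \def\cJ{{\mathcal J}} \def\cK{{\mathcal K}}
\def\cO{{\mathcal O}} \def\cS{{\mathcal S}} \def\cT{{\mathcal T}}
\def\tX{{\widetilde X}}

\begin{document}

\title{The Eisenbud-Goto inequality \\ for surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove the Eisenbud-Goto regularity conjecture in characteristic zero for all smooth threefolds and, more generally, for all threefolds with rational singularities. We also prove it for all surfaces with isolated singularities, in particular for all normal surfaces. The proofs combine generic projections with a differentiation argument, which removes the loss caused by fibers of high regularity. \end{abstract}
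\maketitle

\section*{Introduction}

Let $A$ be a standard graded domain over an algebraically closed field of characteristic zero. Then $A$ is the coordinate ring of a nondegenerate projective variety $X \subset \PP^N$. Let $e$ be the degree and $c$ the codimension of $X$. If $Q$ is generated by a linear system of parameters, the {\it reduction number} $r_Q(A)$ is the top degree of $A/Q$. Its minimum $r(A)$ is attained by generic linear forms [T2], and its maximum $br(A)$ is at most the Castelnuovo-Mumford regularity $\reg A$ [T1]. The regularity also bounds the degrees of the equations and syzygies of $X$. The central problem on these measures of complexity is to decide when the inequality
$$\reg A \le e-c, \eqno{(*)}$$
conjectured by Eisenbud and Goto [EG], holds.

Gruson, Lazarsfeld and Peskine proved $(*)$ for curves [GLP]. It fails in general by the work of McCullough and Peeva [MP], and it already fails for singular surfaces [HK]. Lazarsfeld [L1], following Pinkham [P], proved it for smooth surfaces. Niu [N] extended this to normal surfaces with rational, Gorenstein elliptic or log canonical singularities. For smooth threefolds, Ran [R] treated the range $N \ge 9$ by a study of $4$-secant lines. Kwak proved $(*)$ for $N = 5$ [K2] and obtained the bound $e-c+1$ for all $N$ [K1]. Niu and Park [NP] extended the results of Kwak to threefolds with rational singularities.

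In this paper we prove that $(*)$ holds for
\begin{itemize}
\item every smooth threefold and, more generally, every threefold with rational singularities (Corollary \ref{rational});
\item every surface with isolated singularities, hence every normal surface (Theorem \ref{surface}).
\end{itemize}
The singularities of the surface need not be normal or Cohen-Macaulay. A threefold may also have finitely many arbitrary singular points besides its rational ones (Theorem \ref{threefold}). In this generality one case remains where we only get $e-c+1$: irregular threefolds in $\PP^5$ which are not locally Cohen-Macaulay.

Following [L1] and [K1], we view $A$ as a module over the polynomial ring generated by $\dim A+1$ generic linear forms. In that method a module generator of degree $j \ge 3$ adds $j-2$ to the bound. Such generators are forced by $4$-secant lines and by singular points with large reduction number. In Section 1 we show how to use them at no cost. The annihilator attached to the generators of degree $j+1$ contains the partial derivatives of the one attached to degree $j$, and differentiation lowers degrees by exactly the amount needed. The proof compares ranks of generic matrices, as in the description of $r(A)$ in [T2]. It leads to a criterion for regularity.

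In Section 2 we verify the cohomological hypotheses of this criterion. We apply the duality argument of [L1] to a resolution of singularities and to maps which need not be surjective. This already settles the case of surfaces.

For a threefold, a bad fiber may be a limit of fibers consisting of three collinear points. In Section 3 we study families of multisecant lines in order to control this. We do not have to exclude $4$-secant lines. It suffices to show that the four triples on such a line cannot all stay collinear. In Section 4 this gives an embedded point of a Fitting ideal, to which the criterion applies.

By the Lefschetz principle we may and do work over $\CC$.

\section{Generic linear forms}

Let $A = R/I$, where $R$ is the coordinate ring of $\PP^N$, and put $n = \dim X$. Since $(*)$ is obvious for $c \le 1$ and known for $n \le 1$, we assume throughout that $c \ge 2$ and $n \ge 2$. Write
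$$R = \CC[x_1,\ldots,x_{c-1},y_0,\ldots,y_{n+1}], \qquad S = \CC[y_0,\ldots,y_{n+1}].$$
We take the coordinates to be {\it generic}, that is, outside a countable union of proper closed subsets of the variety of all bases of $R_1$. The linear space $\Lambda = V(y_0,\ldots,y_{n+1})$ does not meet $X$. The projection from $\Lambda$ is a finite map
$$f: X \longrightarrow P := \operatorname{Proj} S = \PP^{n+1},$$
which is birational onto a hypersurface of degree $e$.

For $j \ge 0$ let $F_j = \bigoplus_{|\alpha| \le j}Sx^\alpha \subset R$, and let $A^{(j)}$ be the image of $F_j$ in $A$. For $j \ge 1$ put
$$K_j := A^{(j-1)}:_S A^{(j)}.$$
If $c = 2$, these are the partial elimination ideals of Green [G]. The following property is a relative of the Borel invariance of generic initial ideals.

\begin{Lemma} \label{derivative} If $h \in K_j$, then $h$ and all $\partial h/\partial y_l$ belong to $K_{j+1}$. \end{Lemma}

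\begin{proof} Multiplying by the $x_i$ we see that $h \in K_{j+1}$. For the derivatives we may assume that $h$ is homogeneous. Let $|\alpha| = j$. There is a form $G \in I$, say of degree $m$, with $G - hx^\alpha \in F_{j-1}$.

For $\gamma \in GL(R_1)$ consider the linear map $(F_j)_m \to A_m$ induced by $\gamma$. Since the coordinates are generic, its rank is maximal at $\gamma = 1$. Let $\gamma_s$ be the substitution $y_l \mapsto y_l+sx_i$. The rank is constant for $s$ near $0$. Hence there is a holomorphic family $G_s \in (F_j)_m$ with $G_0 = G$ and $\gamma_s(G_s) \in I$. Differentiating at $s = 0$ we get $x_i\,\partial G/\partial y_l \in I+F_j$. Therefore
$$(\partial h/\partial y_l)\,x_ix^\alpha \in I + F_j.$$
As $i$ and $\alpha$ are arbitrary, $\partial h/\partial y_l \in K_{j+1}$. \end{proof}

Let $\cF_j$, $\cA_j$, $\cK_j$ be the sheaves on $P$ associated with $F_j$, $A^{(j)}$, $K_j$. The sheaves $\cA_j$ form an increasing filtration of $\cA := f_*\cO_X$, with $\cA_j = \cA$ for large $j$, and $\cK_j$ is the annihilator of $\cA_j/\cA_{j-1}$. We fix a finite set $E \subset X$, independent of the coordinates, which will later contain the bad singularities. Put
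$$\cB_j := \ker(\cF_j \to \cA), \qquad Z_j := f(E) \cup \Supp(\cA/\cA_j).$$
By Nakayama's lemma, $\cA_j = \cA$ at a point $w$ if and only if the scheme $f^{-1}(w)$ imposes independent conditions on forms of degree $j$. This is the case if its length is at most $j+1$. We write $(\cO_w,\mm_w)$ for the local ring of $P$ at $w$.

\begin{Theorem} \label{criterion} Let $a \ge 1$, $1 \le b \le a+1$ and $t \ge 0$ be integers, and let $\cJ \subseteq \cK_b$ be an ideal sheaf. Assume that $Z_a$ is finite, that $\cB_a$ is $(t+1)$-regular, and that $H^1(\cJ(t-b)) = 0$. Assume further that every $w \in Z_a$ satisfies one of the following conditions:\par
\noindent {\rm (i)} $\cO_w/\cJ_w$ has finite length;\par
\noindent {\rm (ii)} $b = a$, $(\cA_{a+1})_w = \cA_w$, $\mm_w\cA_w \subseteq (\cA_a)_w$, and $\cJ_w:\mm_w^\infty \not\subseteq \mm_w^2$.\par
\noindent Then $\reg A \le t$. \end{Theorem}

\begin{proof} We have to show that $H^i(\cA(t-i)) = 0$ for $1 \le i \le n$ and that $R_t \to H^0(\cA(t))$ is surjective. The sequence
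$$0 \to \cB_a \to \cF_a \to \cA_a \to 0$$
shows that $H^i(\cA_a(t-i)) = 0$ for $1 \le i \le n$ and that $(F_a)_t$ maps onto $H^0(\cA_a(t))$. Since $\cA/\cA_a$ has finite support, the first assertion follows.

For the second it remains to show that $(F_j)_t$ maps onto $H^0((\cA_j/\cA_{j-1})(t))$ for every $j > a$. The sheaf $\cA_j/\cA_{j-1}$ is a quotient of a direct sum of copies of $(\cO_P/\cK_j)(-j)$, one for each $x^\alpha$ of degree $j$, and these are supported on $Z_a$. After a linear change of the $y_l$ we may assume that $Z_a$ lies in the affine chart $y_0 = 1$. So it suffices to prove that the polynomials in $y_1,\ldots,y_{n+1}$ of degree at most $t-j$ map onto
$$\bigoplus_{w \in Z_a}\cO_w/(\cK_j)_w.$$
We show that the image contains each summand.

Fix $w \in Z_a$ and let $z \in \cJ_w:\mm_w^\infty$. The class of $z$ is a global section of $(\cO_P/\cJ)(t-b)$ supported at $w$. Since $H^1(\cJ(t-b)) = 0$, there is a polynomial $G$ of degree at most $t-b$ such that $G-z \in \cJ_w$ and $G \in \cJ_{w'}$ for all other $w' \in Z_a$. Let $D = (\partial/\partial y_l)^{j-b}$ with $l \ge 1$. By Lemma \ref{derivative} and the Leibniz rule, $D$ maps the stalks of $\cJ$ into those of $\cK_j$. Hence $DG$ has degree at most $t-j$, and its image in the direct sum is $Dz$ at $w$ and zero elsewhere.

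In case (i), $z$ can be any polynomial, hence so can $Dz$. As $\cO_w/(\cK_j)_w$ has finite length, we obtain the whole summand. In case (ii) the summand is zero for $j > a+1$, and it is a quotient of $\cO_w/\mm_w$ for $j = a+1$. We can choose $z \in \mm_w \setminus \mm_w^2$, and then $l$ such that $\partial z/\partial y_l$ is a unit. Again we obtain the whole summand. \end{proof}

\section{Duality and the case of surfaces}

From now on we assume that $X$ has rational singularities outside the finite set $E$. We need the following form of a lemma of [GLP].

\begin{Lemma} \label{wedge} Let $\cG$ be a $0$-regular coherent sheaf on $P$ which is locally free outside a closed set of dimension at most one. Let $\bigwedge^s\cG \to \cH$ be a map of coherent sheaves whose kernel has support of dimension at most one and whose cokernel has finite support. Then $\cH$ is $0$-regular. \end{Lemma}

\begin{proof} We may replace $\cH$ by the image. The sheaf $\cG$ has a resolution whose $i$-th term is a direct sum of copies of $\cO_P(-i)$ [L2, 1.8.8]. Let $\cC_\bullet$ be the alternating summand of the $s$-th tensor power of this resolution. Then $\cC_i$ is again a direct sum of copies of $\cO_P(-i)$. We get a complex
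$$\cdots \to \cC_1 \to \cC_0 \to \cH \to 0$$
which is exact at $\cH$ and whose homology has support of dimension at most one. Let $\mathcal N_i$ and $\cD_i$ be the kernel and the image of the map leaving $\cC_i$. For $q \ge 1$ we have $H^{q+i}(\cC_i(-q)) = 0$. Thus $H^{q+i}(\cD_i(-q))$ embeds in $H^{q+i+1}(\mathcal N_i(-q))$, which is a quotient of $H^{q+i+1}(\cD_{i+1}(-q))$. Descending induction on $i$ gives $H^q(\cH(-q)) = 0$. \end{proof}

Let $\pi: \tX \to X$ be a resolution of singularities and $g = f \circ \pi$. For $j \ge 1$ we define $\mathbf B_j$ by the exact triangle
$$\mathbf B_j \to \cF_j \to Rg_*\cO_\tX \to \mathbf B_j[1],$$
and we put $\cG_j := R\mathcal Hom(\mathbf B_j,\cO_P)$. By Grothendieck duality and the Grauert-Riemenschneider theorem, the dual of $Rg_*\cO_\tX$ is $g_*\omega_\tX(n+2)[-1]$. Hence $\cG_j$ is a sheaf, and there is an exact sequence
\begin{equation} \label{dual} 0 \to \cF_j^* \to \cG_j \to g_*\omega_\tX(n+2) \to 0. \end{equation}
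Dualizing back we get
\begin{equation} \label{ext} \cG_j^* = \cB_j, \qquad \mathcal Ext^1(\cG_j,\cO_P) = g_*\cO_\tX/\cA_j. \end{equation}
Outside $Z_j$ we have $Rg_*\cO_\tX = \cA = \cA_j$, and this sheaf has projective dimension at most one because rational singularities are Cohen-Macaulay. Therefore $\cG_j$ is locally free outside $Z_j$.

Let $r$ be the rank of $\cG_j$. We define the ideal sheaf $\cJ_j$ by requiring that the image of the natural map
$$\det: \textstyle\bigwedge^r\cG_j \to (\bigwedge^r\cG_j)^{**} = \cO_P(c_1(\cG_j))$$
be $\cJ_j(c_1(\cG_j))$. Its zero set is contained in $Z_j$.

\begin{Lemma} \label{annihilator} If $\dim Z_j \le 1$, then $\cJ_j \subseteq \cK_{j+1}$. \end{Lemma}

\begin{proof} The torsion of $\cG_j$ is supported on $Z_j$. By (\ref{dual}) it embeds in a sheaf of pure dimension $n \ge 2$. So $\cG_j$ is torsion-free. Let $s_1,\ldots,s_r$ be local sections and $d = \det(s_1,\ldots,s_r)$. Cramer's rule
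$$d\,v = \sum_{i=1}^r\det(s_1,\ldots,s_{i-1},v,s_{i+1},\ldots,s_r)\,s_i$$
holds generically, hence for every local section $v$. Thus multiplication by $d$ factors through a free module and kills $\mathcal Ext^1(\cG_j,\cO_P)$. By (\ref{ext}), this sheaf contains $\cA_{j+1}/\cA_j$. \end{proof}

In codimension two, as in [K2], we can gain from the following condition:
$$c = 2, \quad I_2 = 0, \quad h^0(\cO_\tX(1)) = N+1, \quad H^1(\cO_\tX) = 0. \eqno{(\dagger)}$$

\begin{Proposition} \label{regular} Let $(a,t_0) = (2,e-c)$, or assume $(\dagger)$ and let $(a,t_0) = (3,e-4)$. Let $j \in \{a-1,a\}$.\par
\noindent {\rm (i)} If $Z_j$ is finite, then $\cB_j$ is $(t_0+1)$-regular.\par
\noindent {\rm (ii)} If $\dim Z_j \le 1$, then $H^1(\cJ_j(t-a)) = 0$ for all $t \ge t_0$. \end{Proposition}

\begin{proof} We first show that $\cG := \cG_j(-a)$ is $0$-regular. By Serre duality this means
$$\mathbb H^q(\mathbf B_j(a-1-q)) = 0 \quad \text{for } 0 \le q \le n.$$
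For $q = 0$ the group is $I_{a-1} = 0$. For $q = 1$ it is the cokernel of $R_{a-2} \to H^0(\cO_\tX(a-2))$, which is zero. For $2 \le q \le n$ it is $H^{q-1}(\cO_\tX(a-1-q))$. This vanishes by the Kawamata-Viehweg theorem if the twist is negative, and by $(\dagger)$ in the remaining case $a = 3$, $q = 2$.

By (\ref{dual}) the first Chern class of $\cG$ is
$$\delta = e+\sum_{|\alpha| \le j}(|\alpha|-a).$$
It equals $e-c-1$ if $a = 2$ and $e-6$ if $a = 3$. In both cases $\delta = t_0-a+1$. The natural maps
$$\textstyle\bigwedge^{r-1}\cG \to \cG^*(\delta) = \cB_j(t_0+1), \qquad \bigwedge^r\cG \to \cJ_j(\delta)$$
are isomorphisms outside $Z_j$, and the second one is surjective. Now (i) and (ii) follow from Lemma \ref{wedge}. \end{proof}

The next result holds in every dimension. It puts no restriction on the length or the regularity of the exceptional fibers.

\begin{Theorem} \label{finite} {\rm (i)} If $Z_1$ is finite, then $\reg A \le e-c$.\par
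\noindent {\rm (ii)} If $Z_2$ is finite, then $\reg A \le e-c+1$.\par
\noindent {\rm (iii)} If $Z_2$ is finite and $(\dagger)$ holds, then $\reg A \le e-c$. \end{Theorem}

\begin{proof} Apply Theorem \ref{criterion} with $(a,b,\cJ)$ equal to $(2,2,\cJ_1)$, $(2,3,\cJ_2)$ and $(3,3,\cJ_2)$, respectively, and with $t$ the asserted bound. The hypotheses on $\cB_a$ and $\cJ$ hold by Lemma \ref{annihilator} and Proposition \ref{regular}. Since the zero set of $\cJ$ is finite, every point satisfies condition (i) of that theorem. \end{proof}

We recall what Mather's theorem on generic projections [M] says for $n \le 3$. It does not require a compact source, so it applies to the smooth locus of $X$. Over every point $w \notin f(\Sing X)$ the germ of $f$ is stable. This has the following consequences for such points.
\begin{itemize}
\item If $n = 2$, only finitely many fibers have length greater than $2$.
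\item If $n = 3$, every fiber has length at most $4$. Those of length $4$ are finite in number and are ordinary quadruple points. Those of length $3$ lie over a set of dimension at most one, and all but finitely many are ordinary triple points.
\end{itemize}
Here an {\it ordinary $m$-fold point} is a fiber of $m$ points near which $f$ embeds $X$ as the hyperplanes $z_1 = 0,\ldots,z_m = 0$ of an analytic coordinate system at $w$.

\begin{Theorem} \label{surface} If $X$ is a surface with at most isolated singularities, then $\reg A \le e-c$. \end{Theorem}

\begin{proof} Take $E = \Sing X$. Every point of $Z_1 \setminus f(E)$ has a fiber of length at least $3$. Hence $Z_1$ is finite, and Theorem \ref{finite}(i) applies. \end{proof}

\section{Multisecant lines}

In this section $X$ is any nondegenerate threefold in $\PP^N$ with $N \ge 6$. The computations belong to the classical theory of focal points of families of lines, which was applied to generic projections in [R].

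Let $U = \CC^{N+1}$. We use the same letter for a point of $\PP^N$ and for a vector representing it. For a smooth point $p \in X$ let $T_p \subset U$ be the $4$-dimensional tangent space of the cone over $X$.

For $m = 3,4$ let $\cS_m \subset X^m$ be the reduced locally closed set of all $m$-tuples $\sigma = (p_1,\ldots,p_m)$ of distinct collinear smooth points. Let $L \subset U$ be the $2$-dimensional span of the $p_i$, and put $\overline T_i = (T_{p_i}+L)/L$. Let $\tau_i \in L^*$ be a nonzero form vanishing at $p_i$. We call $\sigma$ {\it transversal} if there is a linear map $\rho: U/L \to \CC^4$ which sends $\overline T_i$ isomorphically onto the $i$-th coordinate hyperplane for $i = 1,\ldots,m$. This is an open condition. We call $\sigma$ {\it good} if it is transversal and $\dim_\sigma\cS_m \ge 8-m$.

\begin{Lemma} \label{tangent} Let $\sigma$ be good. Then $\cS_m$ is smooth of dimension $8-m$ at $\sigma$. There are linearly independent vectors $v_1,\ldots,v_4 \in U/L$ such that $\overline T_j$ is spanned by the $v_i$ with $i \neq j$. The tangent space of $\cS_m$ at $\sigma$ embeds in $\Hom(L,U/L)$, and its image is
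$$\bigoplus_{i \le m}\CC\,\tau_i \otimes v_i\ \oplus\ \bigoplus_{m < i \le 4}L^* \otimes v_i.$$ \end{Lemma}

\begin{proof} A Zariski tangent vector induces a deformation $\xi \in \Hom(L,U/L)$ of $L$ with $\xi(p_i) \in \overline T_i$. By transversality, $T_{p_i}/\CC p_i \cong \overline T_i \cong \rho(\overline T_i)$. Hence the tangent vector is determined by $\rho\xi$, and $\rho\xi(p_i) = 0$ implies $\xi(p_i) = 0$. The maps $\eta: L \to \CC^4$ with $\eta(p_i) \in \rho(\overline T_i)$ for all $i$ form a space of dimension $8-m$. Since $\sigma$ is good, $\cS_m$ is smooth at $\sigma$ and every such $\eta$ lifts to a tangent vector.

Let $\epsilon_1,\ldots,\epsilon_4$ be the standard basis of $\CC^4$. For $i \le m$ the lift of $\tau_i \otimes \epsilon_i$ vanishes at $p_i$. So it has the form $\tau_i \otimes v_i$, where $\rho(v_i) = \epsilon_i$ and $v_i \in \overline T_j$ for $j \neq i$. If $m = 3$, the lifts of $\tau_1 \otimes \epsilon_4$ and $\tau_2 \otimes \epsilon_4$ are likewise $\tau_1 \otimes v_4$ and $\tau_2 \otimes v_4'$, with $v_4 \in \overline T_2 \cap \overline T_3$ and $v_4' \in \overline T_1 \cap \overline T_3$. Since $\rho$ is injective on $\overline T_3$, we have $v_4 = v_4'$. The assertions follow. \end{proof}

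Thus the good tuples form a smooth open subset $\cS_m^\circ \subset \cS_m$, and each projection $\cS_m^\circ \to X$ is a submersion. For $m = 3$ we have $\CC v_4 = \overline T_1 \cap \overline T_2 \cap \overline T_3$. The space
$$\Theta_\sigma := T_{p_i}+T_{p_j} \quad (i \neq j)$$
has dimension $6$ and does not depend on $i,j$. For a tangent vector $\xi$ let $\Theta'(\xi) \in \Hom(\Theta_\sigma,U/\Theta_\sigma)$ be the derivative of $\Theta$ in the direction $\xi$.

\begin{Lemma} \label{gauss} {\rm (i)} $\Theta'(\tau_i \otimes v_i)$ vanishes on $T_{p_i}+L$ for $i \le m$.\par
\noindent {\rm (ii)} If $m = 3$, then $\Theta'(\xi) = 0$ for all $\xi \in L^* \otimes v_4$.\par
\noindent {\rm (iii)} $\Theta'$ does not vanish identically on any nonempty open subset of $\cS_m^\circ$. \end{Lemma}

\begin{proof} Extend a vector $q \in L$ to a local holomorphic section of the family of the spaces $L$. By Lemma \ref{tangent} its first derivatives are sections of $\Theta$. Hence $\Theta'(\xi)$ vanishes on $L$. Moreover, $\Theta'(\xi)(\eta(q))$ is the class of the second derivative $\partial_\xi\partial_\eta q$ modulo $\Theta_\sigma$. Therefore
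$$\Theta'(\xi)(\eta(q)) = \Theta'(\eta)(\xi(q))$$
for all tangent vectors $\xi,\eta$. So if $\xi(q) = 0$, then $\Theta'(\xi)$ kills all $\eta(q)$. These vectors fill $\overline T_i$ if $q = p_i$, which gives (i). They fill $\Theta_\sigma/L$ if $q$ is a point of the line different from the $p_i$. This gives (ii), since $L^* \otimes v_4$ is spanned by elements vanishing at such points.

If $\Theta$ were constant on an open set, it would contain an open subset of $X$. Then $X$ would lie in a $\PP^5$. This proves (iii). \end{proof}

\begin{Proposition} \label{four} At least one of the four triples contained in a good quadruple is not good. \end{Proposition}

\begin{proof} Suppose that all four are good. Then the same holds on an open subset of $\cS_4^\circ$. On this set, omitting $p_i$ gives a map to $\cS_3^\circ$ which preserves $L$ and $\Theta$. The vector $v_i$ spans $\bigcap_{j \neq i}\overline T_j$. Hence Lemma \ref{gauss}(ii), applied to the triple, gives $\Theta'(\tau_i \otimes v_i) = 0$. The four vectors $\tau_i \otimes v_i$ span the tangent space of $\cS_4^\circ$. This contradicts Lemma \ref{gauss}(iii). \end{proof}

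\begin{Proposition} \label{vertex} Assume that $X$ is not a cone. Then for every $p \in \PP^N$ the set $\cT_p := \{\sigma \in \cS_3^\circ|\ p \in \Theta_\sigma\}$ has dimension at most $4$. \end{Proposition}

\begin{proof} Suppose that $\cT_p$ contains a component of $\cS_3^\circ$, and let $\sigma$ be a general point of this component. Since $X$ is not a cone with vertex $p$, we have $p \notin T_{p_i}$ for $i = 1,2,3$.

We claim that $p \notin T_{p_i}+L$. Otherwise $L \subset T_{p_i}+\CC p$ near $\sigma$. The space on the right is constant along the fibers of the submersion $\sigma \mapsto p_i$, and $\tau_i \otimes v_i$ is tangent to these fibers. Hence $v_i \in (T_{p_i}+\CC p)/L = \overline T_i$, contrary to Lemma \ref{tangent}.

It follows that $\Theta_\sigma = T_{p_i}+L+\CC p$. Since $p$ is a constant section of $\Theta$, it is killed by every $\Theta'(\xi)$. By Lemma \ref{gauss}(i) we get $\Theta'(\tau_i \otimes v_i) = 0$ for $i = 1,2,3$. Together with Lemma \ref{gauss}(ii), this contradicts Lemma \ref{gauss}(iii). \end{proof}

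\section{The case of threefolds}

Let $X$ be a threefold with rational singularities outside finitely many points. Then $\dim \Sing X \le 1$. As in [N] and [NP], we use minimal reductions to control the fibers of $f$ along the singular curves.

A general hyperplane section of $X$ has rational singularities. The multiplicity of a rational surface singularity is its embedding dimension minus one [A]. So at a general point $p$ of a singular curve, the Cohen-Macaulay ring $(\cO_{X,p},\mm)$ has multiplicity at most $\dim_\CC(\mm/\mm^2)-2$. For every minimal reduction $\qq$ of $\mm$ this gives
$$\ell(\cO_{X,p}/\qq) \le \dim_\CC(\mm/\mm^2)-2 \le \ell(\cO_{X,p}/(\qq+\mm^2)),$$
hence $\mm^2 \subseteq \qq$. We choose the finite set $E$ so large that it contains the non-rational points and that $\Gamma := \Sing X \setminus E$ is empty or a smooth curve all of whose points have this property. By generic flatness we may also assume that the embedded tangent cones of $X$ along $\Gamma$ form an algebraic family.

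The center $\Lambda$ now has codimension $5$. Meeting $\Lambda$ is a condition of codimension $4$ on lines. Meeting $\Lambda$ in a line is a condition of codimension $8$ on planes. By Kleiman's transversality theorem, these conditions have at least the same codimension on any family chosen independently of $\Lambda$.

\begin{Lemma} \label{fibers} {\rm (i)} If $p \in E$, then $p$ is the only point of $X$ over $f(p)$.\par
\noindent {\rm (ii)} $\dim Z_1 \le 1$, and the fiber over all but finitely many points of $Z_1$ is an ordinary triple point whose points are collinear.\par
\noindent {\rm (iii)} $Z_2$ is finite, and the fiber over every point of $Z_2 \setminus f(E)$ is an ordinary quadruple point whose points are collinear. \end{Lemma}

\begin{proof} The line through two points of a fiber meets $\Lambda$. Since $E \times X$ has dimension at most $3$, we get (i). In the same way, no fiber contains two singular points, and only finitely many fibers contain a point of $\Gamma$ together with another point.

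The tangent cones along $\Gamma$ sweep out a set of dimension at most $4$, which misses $\Lambda$. Hence, for $p \in \Gamma$, the ideal of the fiber in $\cO_{X,p}$ is a reduction of $\mm$. So it contains $\mm^2$.

Next we show that no fiber contains a point $p \in \Gamma$ and a subscheme $\zeta$ of length two of the smooth locus. The pairs $(p,\zeta)$ depend on $7$ parameters, which excludes those spanning a plane. Consider an irreducible family of collinear pairs. It suffices to show that its lines sweep out a set of dimension at most $4$. Suppose not, and take a general member and a point $q$ of $\zeta$. Then $(p,q)$ is a general point of a component of $\Gamma \times X$. By Terracini's lemma the tangent spaces of the cones satisfy $\dim(T_p\Gamma+T_q) = 6$. In particular $p \notin T_q$, so $\zeta$ consists of $q$ and a second point $q'$ of the line $L = \langle p,q\rangle$. Varying $p$ and $q$ and differentiating the linear relation between the three points we get $T_p\Gamma+T_q \subseteq T_{q'}+L$. This is impossible, as the latter space has dimension at most $5$.

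Thus a fiber through $p \in \Gamma$ consists of a subscheme of $\operatorname{Spec}\cO_{X,p}/\mm^2$ and, for finitely many $p$, one further reduced point. The first part imposes independent conditions on linear forms. The square of a linear form separates it from the further point. Hence $f(\Gamma)$ meets $Z_1$ in a finite set and does not meet $Z_2$. The rest follows from Mather's theorem, since four distinct points fail to impose independent conditions on quadrics only if they are collinear. \end{proof}

\begin{Lemma} \label{local} Assume that $N \ge 6$ and that $X$ is not a cone.\par
\noindent {\rm (i)} Every point of $f(E)$ is isolated in $Z_1$.\par
\noindent {\rm (ii)} If $w \in Z_2 \setminus f(E)$, then $(\cA_3)_w = \cA_w$, $\mm_w\cA_w \subseteq (\cA_2)_w$, and $(\cJ_1)_w:\mm_w^\infty \not\subseteq \mm_w^2$. \end{Lemma}

\begin{proof} For $\cT \subseteq \cS_m$ let $\cT(\Lambda)$ be the set of tuples in $\cT$ whose line meets $\Lambda$. We have $\dim\cT(\Lambda) \le \dim\cT-4$ if $\cT$ is a component of $\cS_m$. By Proposition \ref{vertex}, $\cT_p(\Lambda)$ is finite for all $p \in E$.

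Let $\widehat\Lambda \subset U$ be the cone over $\Lambda$. A collinear tuple contained in an ordinary multiple point is transversal: take for $\rho$ the projection $U/L \to U/(L+\widehat\Lambda) \cong \CC^4$. By the dimension count, such a quadruple is always good, and such a triple is good if it is not isolated in $\cS_3(\Lambda)$.

(i) Suppose that an irreducible curve $C \subseteq Z_1$ passes through $f(p)$ with $p \in E$. By Lemma \ref{fibers}(ii) there is a smooth irreducible curve $C' \subseteq \cS_3^\circ(\Lambda)$, consisting of ordinary triple points, with dense image in $C$. Let $\xi$ be a tangent vector of $C'$. The point $u$ where the line meets $\Lambda$ moves inside $\Lambda$, so that $\rho\xi(u) = 0$. Since $u$ is different from the $p_i$, Lemma \ref{tangent} shows that $\xi \in L^* \otimes v_4$. By Lemma \ref{gauss}(ii), $\Theta$ is constant along $C'$. The closure of the curve traced by $p_1$ lies in this fixed linear space. It maps onto $C$, so it contains $p$ by Lemma \ref{fibers}(i). Thus $C' \subseteq \cT_p(\Lambda)$, a contradiction.

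(ii) By faithful flatness we may work in the analytic local ring $\cO = \CC\{z_1,\ldots,z_4\}$ at $w$, where
$$\cA = \cO/(z_1) \times \cdots \times \cO/(z_4).$$
Choose a linear combination $x$ of the dehomogenized $x_i$ which separates the four points, and let $a_1,\ldots,a_4 \in \cO$ represent its components. The differences $a_i-a_j$ with $i \neq j$ are units. Hence $1,x,x^2,x^3$ generate $\cA$.

Let $\{i,j,k,l\} = \{1,2,3,4\}$. The element $z_j(x-a_k)(x-a_l)$ belongs to $\cA_2$. Its $i$-th component is a unit multiple of $z_j$, and its other components are zero. This proves $\mm_w\cA \subseteq \cA_2$.

The complex $\mathbf B_1$ is represented by the map $\cO^4 \oplus \cF_1 \to \cO^4$ given by the diagonal matrix with entries $z_1,\ldots,z_4$ and by lifts of $1,x_1,\ldots,x_{c-1}$. The module $\cG_1$ is the cokernel of the transpose. Therefore $\cJ_1$ is the ideal of maximal minors of this map. Taking the $i$-th and $j$-th columns of the diagonal matrix and the columns of $1$ and $x$, we get the minor $\pm z_iz_j(a_k-a_l)$. Hence
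$$z_iz_j \in \cJ_1 \quad \text{for all } i \neq j.$$

Over the punctured $z_i$-axis the fiber consists of three points, near the $p_j$ with $j \neq i$. If this axis lies in $Z_1$, these points are collinear, and so the triple obtained by omitting $p_i$ is good. By Proposition \ref{four} some axis, say the $z_1$-axis, does not lie in $Z_1$. Then some $h \in \cJ_1$ does not vanish identically on it. The ideal $\cJ_1:z_1$ contains $(z_2,z_3,z_4,h)$, hence a power of $\mm_w$. Thus $z_1 \in \cJ_1:\mm_w^\infty$. \end{proof}

\begin{Theorem} \label{threefold} Let $X \subset \PP^N$ be a nondegenerate threefold with rational singularities outside finitely many points. If $N = 5$, assume that $X$ is locally Cohen-Macaulay or that $H^1(\cO_\tX) = 0$. Then
$$\reg A \le e-c.$$
Without the additional assumption for $N = 5$ we have $\reg A \le e-c+1$. \end{Theorem}

\begin{proof} The last statement follows from Lemma \ref{fibers}(iii) and Theorem \ref{finite}(ii).

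If $X$ is a cone, its base is a surface with isolated singularities and with the same degree, codimension and regularity. Then Theorem \ref{surface} applies. So assume that $X$ is not a cone.

Let $N \ge 6$. We apply Theorem \ref{criterion} with $a = b = 2$, $t = e-c$ and $\cJ = \cJ_1$. By Lemma \ref{fibers}, $Z_2$ is finite and $\dim Z_1 \le 1$. Hence Lemma \ref{annihilator} and Proposition \ref{regular} give the hypotheses on $\cB_2$ and $\cJ_1$. Lemma \ref{local} gives condition (i) at the points of $f(E)$ and condition (ii) at the other points of $Z_2$. Therefore $\reg A \le e-c$.

Let $N = 5$. Then $\Lambda$ is a general point. If $X$ lies on a quadric, we may take its equation to be monic in $x_1$. Then $\cA_1 = \cA$, and Theorem \ref{finite}(i) applies. If $I_2 = 0$, it suffices by Theorem \ref{finite}(iii) to verify the last two conditions of $(\dagger)$.

A general hyperplane section $X' \subset \PP^4$ is a normal surface, so that $h^0(\cO_\tX(1)) \le h^0(\cO_{X'}(1))+1$. Suppose that $h^0(\cO_\tX(1)) > 6$. Then $X'$ is an isomorphic projection of a nondegenerate surface $X'' \subset \PP^5$, whose secant variety is therefore not $\PP^5$. By Severi's theorem [D], $X''$ is a cone or the Veronese surface. It is not a cone, because the vertex would have embedding dimension $5$. Hence $e = 4$, and $|\cO_\tX(1)|$ maps $\tX$ onto a threefold of minimal degree in $\PP^6$ with the Veronese surface as a hyperplane section. By the classification of varieties of minimal degree [EH], this threefold is a cone. So is its finite linear projection $X$, a contradiction. Thus $h^0(\cO_\tX(1)) = 6$.

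It remains to show that $H^1(\cO_\tX) = 0$ if $X$ is locally Cohen-Macaulay. In this case $X$ is normal, so $\operatorname{Pic}^0X$ is an abelian variety of dimension $h^1(\cO_X)$. A subvariety of $\PP^N$ of dimension greater than $N/2$ has no nontrivial finite \'etale covers [FH]. Hence $\operatorname{Pic}^0X$ has no torsion, and $H^1(\cO_X) = 0$. Since $\omega_X/\pi_*\omega_\tX$ has finite support, we get
$$H^1(\cO_\tX)^* \cong H^2(\pi_*\omega_\tX) \cong H^2(\omega_X) \cong H^1(\cO_X)^* = 0.$$
This completes the proof. \end{proof}

\begin{Corollary} \label{rational} If $X$ is a threefold with rational singularities, in particular if $X$ is a smooth threefold, then
$$br(A) \le \reg A \le e-c,$$
and the ideal of $X$ is generated by forms of degree at most $e-c+1$. \end{Corollary}

\begin{proof} Rational singularities are Cohen-Macaulay, so Theorem \ref{threefold} applies. The first inequality is [T1, Proposition 3.2]. \end{proof}

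We do not know whether the additional assumption for $N = 5$ in Theorem \ref{threefold} can be dropped. Our argument also does not settle smooth fourfolds, for which $Z_1$ and $Z_2$ may be larger. We raise the question whether $(*)$ holds for all normal threefolds.

\section*{References}

\noindent [A] M.~Artin, On isolated rational singularities of surfaces, Amer. J. Math. 88 (1966), 129-136.\par
\noindent [D] M.~Dale, Severi's theorem on the Veronese-surface, J. London Math. Soc. 32 (1985), 419-425.\par
\noindent [EG] D.~Eisenbud and S.~Goto, Linear free resolutions and minimal multiplicity, J. Algebra 88 (1984), 89-133.\par
\noindent [EH] D.~Eisenbud and J.~Harris, On varieties of minimal degree (a centennial account), Proc. Sympos. Pure Math. 46, Part 1 (1987), 3-13.\par
\noindent [FH] W.~Fulton and J.~Hansen, A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings, Ann. of Math. 110 (1979), 159-166.\par
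\noindent [G] M.~Green, Generic initial ideals, in: Six lectures on commutative algebra, 119-186, Progr. Math. 166, Birkh\"auser, 1998.\par
\noindent [GLP] L.~Gruson, R.~Lazarsfeld and C.~Peskine, On a theorem of Castelnuovo, and the equations defining space curves, Invent. Math. 72 (1983), 491-506.\par
\noindent [HK] J.~I.~Han and S.~Kwak, Projected surfaces in $\PP^4$ as counterexamples to the Eisenbud-Goto regularity conjecture, Trans. Amer. Math. Soc. 377 (2024).\par
\noindent [K1] S.~Kwak, Castelnuovo regularity for smooth subvarieties of dimensions 3 and 4, J. Algebraic Geom. 7 (1998), 195-206.\par
\noindent [K2] S.~Kwak, Castelnuovo-Mumford regularity bound for smooth threefolds in $\PP^5$ and extremal examples, J. Reine Angew. Math. 509 (1999), 21-34.\par
\noindent [L1] R.~Lazarsfeld, A sharp Castelnuovo bound for smooth surfaces, Duke Math. J. 55 (1987), 423-429.\par
\noindent [L2] R.~Lazarsfeld, Positivity in algebraic geometry I, Springer, 2004.\par
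\noindent [M] J.~Mather, Generic projections, Ann. of Math. 98 (1973), 226-245.\par
\noindent [MP] J.~McCullough and I.~Peeva, Counterexamples to the Eisenbud-Goto regularity conjecture, J. Amer. Math. Soc. 31 (2018), 473-496.\par
\noindent [N] W.~Niu, Castelnuovo-Mumford regularity bounds for singular surfaces, Math. Z. 280 (2015), 609-620.\par
\noindent [NP] W.~Niu and J.~Park, A Castelnuovo-Mumford regularity bound for threefolds with rational singularities, Adv. Math. 401 (2022), arXiv:2203.04601.\par
\noindent [P] H.~Pinkham, A Castelnuovo bound for smooth surfaces, Invent. Math. 83 (1986), 321-332.\par
\noindent [R] Z.~Ran, Local differential geometry and generic projections of threefolds, J. Differential Geom. 32 (1990), 131-137.\par
\noindent [T1] N.~V.~Trung, Reduction exponent and degree bound for the defining equations of graded rings, Proc. Amer. Math. Soc. 101 (1987), 229-236.\par
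\noindent [T2] N.~V.~Trung, Constructive characterization of the reduction numbers, Compositio Math. 137 (2003), 99-113, arXiv:math/0209375.\par

\end{document}
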